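# Smoothly conjugate polynomial automorphisms of $\mathbb C^2$ are polynomially conjugate, up to complex conjugation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ and $g$ be polynomial automorphisms of $\mathbb C^2$ of positive entropy. We prove that a topological conjugacy between their Julia sets which is differentiable at one saddle point, with invertible differential, is the restriction of a polynomial automorphism or of the complex conjugate of one. In particular, if $f$ and $g$ are $C^1$ conjugate, then $f$ is polynomially conjugate to $g$ or to $\bar g$. This solves the smooth rigidity problem of Friedland and Milnor in every degree, with no genericity assumption.

## 1. Introduction

A polynomial automorphism $f$ of $\mathbb C^2$ is *loxodromic* if $d(f)=\lim \deg(f^n)^{1/n}>1$. Let $J_f^*$ be the closure of the set of its saddle periodic points. Write $\bar g$ for the map obtained by conjugating the coefficients of $g$.

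Friedland and Milnor [FM] asked how far a holomorphic or smooth conjugacy class determines a loxodromic automorphism. The best previous results known to me are the following.

- Friedland and Milnor [FM, §7] settled the holomorphic problem in degrees 2 and 3. They also showed that if quadratic Hénon maps $f,g$ are $C^1$ conjugate, then $f$ is polynomially conjugate to $g$ or $\bar g$.
- Cantat and Dujardin [CD1, Theorem A] proved that a biholomorphism of the whole of $\mathbb C^2$ conjugating two loxodromic automorphisms is polynomial.
- In [CD2, Theorem A] they proved that $f$ is polynomially conjugate to $g$ or $\bar g$ if the conjugacy is a real-analytic diffeomorphism of $\mathbb C^2$ and $f$ has a saddle point with two non-real eigenvalues.
- In [CD3, Theorem C] they proved that $C^1$ conjugacy classes are finite among Hénon maps of a given degree, and among compositions of Hénon maps with given multidegree and multi-Jacobian.

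Our main result is the following.

**Theorem 1.** *Let $f,g$ be loxodromic, with $d(g)\le d(f)$. Let $\varphi:J_f^*\to\mathbb C^2$ be continuous, with $\varphi\circ f=g\circ\varphi$. Suppose there are a saddle periodic point $p$ of $f$ and an invertible $\mathbb R$-linear map $L$ of $\mathbb C^2$ such that*
$$\varphi(q)=\varphi(p)+L(q-p)+o(\|q-p\|)\qquad(q\to p,\ q\in J_f^*).$$
*Then $\varphi$ or $\bar\varphi$ is the restriction of a polynomial automorphism, which conjugates $f$ to $g$ or to $\bar g$ respectively. If $L$ is complex linear, the first alternative holds.*

**Corollary 2.** *Let $f,g$ be loxodromic.*

1. *If $f$ and $g$ are conjugate by a $C^1$ diffeomorphism of $\mathbb R^4$, then $f$ is polynomially conjugate to $g$ or $\bar g$. It suffices to have a $C^1$ diffeomorphism between neighborhoods of $J_f^*$ and $J_g^*$ that conjugates $f|_{J_f^*}$ to $g|_{J_g^*}$.*
2. *A biholomorphism between connected neighborhoods of $J_f^*$ and $J_g^*$ that conjugates $f|_{J_f^*}$ to $g|_{J_g^*}$ is the restriction of a polynomial automorphism.*

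Part 2 removes the assumption in [CD1] that the conjugacy is globally defined. Part 1 removes both the analyticity and the eigenvalue hypothesis from [CD2]. It also replaces finiteness in [CD3] by uniqueness up to polynomial conjugacy and complex conjugation.

Differentiability cannot be dropped, since horseshoes are structurally stable. A smooth conjugacy need not be polynomial away from the Julia set [CD1, §3].

The proof also identifies the *unstably real* maps of [CD2, §2], those for which some slice of the forward Julia set lies in a $C^1$ curve.

**Theorem 3.** *An unstably real loxodromic automorphism is polynomially conjugate to an automorphism with real coefficients whose set $J^*$ lies in $\mathbb R^2$.*

**Method.** Section 3 proves an algebraicity theorem for functions on the stable and unstable manifolds of one saddle that agree at homoclinic points. Its proof is a dimension count, inspired by Siegel's auxiliary polynomials and by degree reduction in incidence geometry [GK].

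Sections 4–6 show that $\varphi$ or $\bar\varphi$ provides such functions. They use asymptotics along homoclinic orbits, in the spirit of [EvS], [JX] and [CD2]. The idea of studying the slope of the stable direction modulo polynomials comes from the "templates" of [TZ].

## 2. Preliminaries

We assume that $f$ is a composition of Hénon maps, so that $\deg f^{\pm1}=d:=d(f)$. We fix a saddle fixed point $p$, with eigenvalues $|\mu|<1<|\lambda|$. We write $\mathbb D_r=\{|z|<r\}$ and $\mathbb D=\mathbb D_1$. Absolute values are understood inside $O(\cdot)$ and $o(\cdot)$.

We use the following known facts.

**(F1)** The map $f$ preserves no algebraic curve [BS1, Proposition 4.2] and no algebraic foliation [Br].

**(F2)** The unstable manifold of any saddle meets the stable manifold of any saddle transversally. The transverse homoclinic points of $p$ form a dense subset of $J^*_f$ [BLS1, §9].

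**(F3)** There are $c>0$ and an affine bidisc, identified with $\mathbb D^2$, with the following properties. Call a holomorphic graph in $\mathbb D^2$ over the first factor *horizontal* if its slope is below a suitable fixed bound, and define *vertical* graphs likewise.

- Some saddle periodic point has a horizontal graph in its unstable manifold and a vertical graph in its stable manifold.
- For large $n$, the image of a horizontal graph under $f^n$ contains at least $cd^n$ pairwise disjoint horizontal graphs lying in $\mathbb D\times\mathbb D_{1/10}$. The symmetric statement holds for vertical graphs and $f^{-n}$.

This is [BLS2, §2 and the proof of Lemma 6], applied to a Pesin box that is small compared with its common chart.

**(F4)** If $\Delta$ is a holomorphic disc and $\chi\ge0$ is a test function on it, then $d^{-n}(f^{\pm n})_*(\chi[\Delta])$ converges to a multiple of the Green current $T^\mp$ [BS3, §1]. The currents $T^\pm$ have locally Hölder continuous potentials [FS].

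Let $u,v:\mathbb C\to\mathbb C^2$ be injective immersions parametrizing $W^u(p)$ and $W^s(p)$, with
$$u(0)=v(0)=p,\qquad f(u(z))=u(\lambda z),\qquad f(v(w))=v(\mu w).$$
Their images are Zariski dense by (F1). Let $\Omega$ be the constant holomorphic 2-form with $\Omega(u'(0),v'(0))=1$. Put
$$\theta(z,w)=\Omega(u'(z),v'(w)),\qquad \mathcal H=\{(z,w)\ne(0,0):u(z)=v(w),\ \theta(z,w)\neq0\}.$$
Since the Jacobian of $f$ is constant, $\theta(\lambda z,\mu w)=\theta(z,w)$ whenever $u(z)=v(w)$.

Let $S^u$ and $S^s$ be the two projections of $\mathcal H$. A point of either set determines its pair. Both sets accumulate at $0$, because $\lambda S^u=S^u$ and $\mu S^s=S^s$. Thus a meromorphic function on $\mathbb C$ is determined by its values on either set. In particular, $J_f^*$ is Zariski dense.

"By symmetry" refers to replacing $(f,u,v,\Omega)$ by $(f^{-1},v,u,-\Omega)$. This does not change $\theta$.

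Let $\mathbb C(u)$ be the field generated by the coordinates of $u$. It is isomorphic to the field of rational functions on $\mathbb C^2$.

**Lemma 4.** *Let $\mathcal K$ be a field of meromorphic functions on $\mathbb C$ that is a finite extension of $\mathbb C(u)$ and is stable under $h(z)\mapsto h(\lambda z)$. Then $\mathcal K=\mathbb C(u)$.*

*Proof.* The substitution induces the automorphism $f^*$ of $\mathbb C(u)$. Comparing degrees shows that it is an automorphism of $\mathcal K$. Hence $f$ lifts to the normalization $Y\to\mathbb C^2$ of the plane in $\mathcal K$. The branch locus is $f$-invariant, so it is finite by (F1). Its complement is simply connected and $Y$ is irreducible, so the covering has degree one. ∎

## 3. An algebraicity theorem

Let $T(r,h)$ denote the Nevanlinna characteristic. A *matching pair* is a pair $(h^u,h^s)$ of meromorphic functions on $\mathbb C$ such that $h^u(z)=h^s(w)$ in $\mathbb P^1$ for all $(z,w)\in\mathcal H$, and
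$$T(|\lambda|^n,h^u)=O(d^n),\qquad T(|\mu|^{-n},h^s)=O(d^n).$$
We call this growth *moderate*. It is preserved by field operations and differentiation. The coordinates of $u$ and $v$ have moderate growth, by their functional equations.

**Theorem 5.**

1. *If $(h^u,h^s)$ is a matching pair, then $h^u$ is algebraic over $\mathbb C(u)$.*
2. *Let $(h_i^u,h_i^s)$ be finitely many matching pairs. Suppose the field generated over $\mathbb C(u)$ by the $h_i^u$ is stable under $z\mapsto\lambda z$. Then there are rational functions $R_i$ on $\mathbb C^2$ with $h_i^u=R_i\circ u$ and $h_i^s=R_i\circ v$.*

For a polynomial $P$ in three variables, the identity theorem gives
$$P(u,h^u)\equiv0\iff P(v,h^s)\equiv0. \tag{3.1}$$
So part 2 follows from part 1 and Lemma 4. To prove part 1 we need a one-variable estimate.

**Lemma 6.** *Let $0<\delta<1/10$. Let $F$ be holomorphic on $\mathbb D$ with at most $m$ zeros, and suppose that the Riesz measure of $\log^+|F|$ has mass at most $m$. If $|F|\le1$ at $m+1$ points of $\mathbb D_{1/10}$ with mutual distances at least $\delta/2$, then*
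$$\log|F(z)|\le Cm\log(1/\delta)\qquad(|z|\le 1/2),$$
*where $C$ is an absolute constant.*

*Proof.* One of the points, say $z_1$, is the center of a zero-free disc of radius $\delta/4$. By the minimum principle, for every $r<\delta/4$ there is a point $z_r$ with $|z_r-z_1|=r$ and $|F(z_r)|\le1$.

Write $\log^+|F|=H-G$, where $G\ge0$ is the Green potential of the Riesz measure $\omega$ and $H\ge0$ is harmonic. Then
$$H(z_r)=G(z_r)\le\int\log\frac{2}{\big|r-|\zeta-z_1|\big|}\,d\omega(\zeta).$$
The average of the right side over $0<r<\delta/4$ is at most $m\log(16e/\delta)$. So $H$ satisfies this bound at some point of $\mathbb D_{1/2}$. Harnack's inequality finishes the proof. ∎

### Proof of Theorem 5(1)

Suppose that no nonzero $P$ satisfies the identities in (3.1).

**Step 1: grids.** A *grid* consists of a holomorphic chart defined near $\overline{\mathbb D}^2$, constants $c>0$ and $R\ge1$, and, for infinitely many $n$, two finite families of graphs, called *plaques*:

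- $\mathcal A_n$ consists of at least $cd^n$ disjoint holomorphic graphs $y=a(x)$, with $a:\mathbb D\to\mathbb D_{1/10}$, contained in $u(\mathbb D_{R|\lambda|^n})\setminus\{p\}$;
- $\mathcal B_n$ consists of at least $cd^n$ disjoint holomorphic graphs $x=b(y)$, with $b:\mathbb D\to\mathbb D_{1/10}$, contained in $v(\mathbb D_{R|\mu|^{-n}})\setminus\{p\}$.

By (F2), (F3) and the inclination lemma, $W^u(p)$ contains a horizontal graph and $W^s(p)$ contains a vertical graph. Applying (F3) to these, and discarding any plaque through $p$, gives a grid.

By the Schwarz lemma, plaques have slope at most $2/15$ over $\mathbb D_{1/2}$. Each $a\in\mathcal A_n$ meets each $b\in\mathcal B_n$ in exactly one point. This is a transverse homoclinic point in $\mathbb D_{1/10}^2$.

Every grid has the following property, for some $C,\eta>0$.

**(NC)** *For every small $r>0$ and all $n\ge n(r)$, a ball of radius $r$ centered in $\mathbb D_{1/2}^2$ meets at most a proportion $Cr^\eta$ of the plaques of either family.*

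Indeed, each plaque meeting the ball has area at least a constant times $r^2$ in the doubled ball. By Hölder continuity, $T^\pm$ has mass $O(r^{2+\eta})$ there. The convergence in (F4) gives the bound for a fixed ball, and a finite covering makes it uniform.

**Step 2: there is a grid whose plaques contain no poles.** We view $h^u$ and $h^s$ as functions on the plaques of $\mathcal A_n$ and $\mathcal B_n$ respectively. They have $O(d^n)$ poles there in total. After discarding at most half of each family, each plaque contains at most $k$ poles, with $k$ independent of $n$.

Call $(a,b)$ *good* if the point $a\cap b$ is at distance at least $\varepsilon$ from the poles on $a$ and on $b$. Fix $\varepsilon$ small. By (NC), at least half of the pairs are good for large $n$.

Put $r=\varepsilon/10$. By Montel's theorem, the holomorphic maps $\mathbb D\to\mathbb D_{1/10}$ can be divided into finitely many classes of diameter less than $r/10$ in the sup norm on $\mathbb D_{1/2}$. For infinitely many $n$, one fixed pair of classes contains a fixed positive proportion of the good pairs. Keep only the plaques occurring in these good pairs.

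Choose $a_0,b_0$ in the two classes and use the coordinates
$$x'=\frac{x-b_0(y)}r,\qquad y'=\frac{y-a_0(x)}r.$$
By the slope bounds, these define a chart whose unit bidisc has diameter less than $\varepsilon$. In this bidisc the retained plaques are graphs with values in $\mathbb D_{1/10}$, and the bidisc contains all their intersection points. By goodness, the restricted plaques contain no poles. We use this new grid from now on.

**Step 3: counting zeros.** Let $E$ be the space of polynomials of degree at most $D$ in three variables, and put $N=\dim E=\binom{D+3}3$. We take $D$ large, and then $n$ large depending on $D$. Each $P\in E$ induces holomorphic functions $P_a(x)$ and $P_b(y)$ on $\mathbb D$, by restricting $P(u,h^u)$ and $P(v,h^s)$ to plaques. They agree at $a\cap b$, and they are not identically zero if $P\neq0$.

We claim that there is $C_0$, independent of $D$, such that for $n\ge n(D)$ and every $P\in E\setminus\{0\}$,
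$$\sum_{a\in\mathcal A_n}\#\{P_a=0\}\le C_0Dd^n, \tag{3.2}$$
counting multiplicities.

Write $h^u=h_1/h_0$, with $h_0,h_1$ entire and without common zeros. Put $\Psi=(h_0,h_0u,h_1)$ and $F=h_0^DP(u,h^u)$. Normalize $P$ so that the moduli of its coefficients sum to 1. Then $F$ is entire and $|F|\le\|\Psi\|^D$. By moderate growth, the mean of $\log|F|$ on the circle of radius $eR|\lambda|^n$ is at most $CDd^n$.

By compactness of the set of normalized $P$, the quantity $\max_{|z|\le1/2}|F|$ is bounded away from zero and $\max_{|z|\le1}|F|$ is bounded above, in terms of $D$ only. By Poisson's inequality, the mean of $\log|F|$ on the unit circle is then bounded below in terms of $D$ only. Jensen's formula gives (3.2). The same bound holds for $\mathcal B_n$.

For nonconstant $P$, the Riesz mass of $\log^+|P_a|$ is the mean over $t$ of the number of zeros of $P_a-e^{it}$. Put $m=\lceil4C_0D/c\rceil$. Applying (3.2) to $P$ and to all $P-e^{it}$ gives:

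**(Z)** *For each nonconstant $P\in E$, on at least half of the plaques of each family, the induced function $F$ has at most $m$ zeros and $\log^+|F|$ has Riesz mass at most $m$.*

**Step 4: propagating bounds.** Put $\delta=D^{-4/\eta}$. Call $a_1,a_2\in\mathcal A_n$ *separated* if $|a_1-a_2|\ge\delta$ on $\mathbb D_{1/10}$. By the slope bounds, their intersections with any $b\in\mathcal B_n$ then have $y$-coordinates at distance at least $\delta/2$.

If $a_1\ne a_2$ are not separated, Harnack's inequality for the positive harmonic function $-\log|a_1-a_2|$ gives $|a_1(0)-a_2(0)|<\delta^{1/2}$. By (NC), the proportion of plaques not separated from a given one is at most $CD^{-2}$. For large $D$ this is at most $1/(4(m+1))$.

Let $\mathcal S$ be the set of ordered $(m+1)$-tuples of pairwise separated plaques of $\mathcal A_n$. Choosing plaques one at a time, we see that any subfamily containing at least half of $\mathcal A_n$ supplies at least $(|\mathcal A_n|/4)^{m+1}$ such tuples. The same holds for $\mathcal B_n$.

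Let $S\in\mathcal S$, and suppose that $|P_a|\le1$ on $\mathbb D_{1/10}$ for all $a\in S$. By (Z) and Lemma 6, we have $|P_b|\le e^\ell$ on $\overline{\mathbb D}_{1/2}$ for at least half of the $b\in\mathcal B_n$, where
$$\ell=Cm\log(1/\delta)=O(D\log D).$$
Choose a separated tuple among these $b$ and repeat the argument with $e^{-\ell}P$. We obtain
$$|P_a|\le e^{2\ell}\text{ on }\overline{\mathbb D}_{1/2}\quad\text{for at least half of the }a\in\mathcal A_n. \tag{3.3}$$
For constant $P$ this is trivially true.

**Step 5: comparing volumes.** For $S\in\mathcal S$ and $r<1$, define a Hermitian norm on $E$ by
$$\|P\|_{S,r}^2=\sum_{a\in S}\frac1{2\pi}\int_0^{2\pi}|P_a(re^{it})|^2\,dt.$$
Let $V(S,r)$ be the volume of its unit ball, for a fixed Lebesgue measure on $E$.

If $\|P\|_{S,1/4}\le1$, then $|P_a|\le2$ on $\mathbb D_{1/10}$ for $a\in S$. By (3.3), there are at least $(|\mathcal A_n|/4)^{m+1}$ tuples $S'\in\mathcal S$ with
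$$\|P\|_{S',1/2}\le M:=2\sqrt{m+1}\,e^{2\ell}.$$
Integrate this count over $P$ and use $|\mathcal S|\le|\mathcal A_n|^{m+1}$. This gives
$$\max_SV(S,1/4)\le4^{m+1}M^{2N}\max_SV(S,1/2). \tag{3.4}$$

On the other hand, the $P$ for which all $P_a$, $a\in S$, vanish to order at least $k$ at $0$ form a subspace of codimension at most $k(m+1)$. On this subspace, $\|P\|_{S,1/4}\le2^{-k}\|P\|_{S,1/2}$. By the min-max principle, the singular values $s_0\ge\dots\ge s_{N-1}$ of the first norm relative to the second satisfy $s_j\le2^{-\lfloor j/(m+1)\rfloor}$. Hence
$$\frac{V(S,1/2)}{V(S,1/4)}=\prod_j s_j^2\le 2^{\,2N-N(N-1)/(m+1)}. \tag{3.5}$$

Together, (3.4) and (3.5) give $N=O(m\log M)=O(D^2\log D)$, with constants independent of $D$ and $n$. Since $N\ge D^3/6$, this is a contradiction for large $D$. ∎

## 4. Asymptotics of homoclinic points

From now on, a *polynomial* on a subset of $\mathbb C$ means a polynomial in the complex variable. An *$\mathbb R$-polynomial* is a polynomial in the variable and its conjugate, with complex coefficients.

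### Coordinates along the unstable manifold

**Lemma 7.** *There are entire maps $e_1,e_2:\mathbb C\to\mathbb C^2$ of moderate growth and polynomials $p_1,p_2,p_3$ such that $\Xi(x,y)=u(x)+ye_1(x)+y^2e_2(x)$ satisfies*
$$\Xi^*\Omega=(1+O(y^2))\,dx\wedge dy,\qquad f\circ\Xi=\Xi\circ\mathcal N+O(y^3),$$
*where*
$$\mathcal N(x,y)=\big(\lambda x+yp_1(x)+y^2p_2(x),\ \mu y+y^2p_3(x)\big).$$

*Proof.* Near $x=0$, choose $e_1$ with $\Omega(u',e_1)=1$ and take $e_2=0$. Since $f$ has constant Jacobian, it has the stated form in this chart, with holomorphic germs $p_i$.

Make successively the coordinate changes $x\mapsto x+k(x)y$, then $y\mapsto y+k(x)y^2$, then $x\mapsto x+k(x)y^2$, with a new germ $k$ each time. They add to $p_1$, $p_3$ and $p_2$, respectively, the germs
$$\mu k(\lambda x)-\lambda k(x),\qquad \mu^2k(\lambda x)-\mu k(x),\qquad \mu^2k(\lambda x)-\lambda k(x).$$
None of them alters the coefficients already treated. These three operators are diagonal on Taylor series, with eigenvalues tending to infinity. So we can make all the $p_i$ polynomials.

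Now write $\Omega=(1+j(x)y+O(y^2))\,dx\wedge dy$. The identity $f^*\Omega=\lambda\mu\,\Omega$ shows that $j(x)-\mu j(\lambda x)$ is a polynomial, so $j$ is a polynomial. The change $y\mapsto y+j(x)y^2/2$ removes $j$ and keeps the $p_i$ polynomial. Truncating the chart at order two in $y$ defines $\Xi$ near $x=0$.

The coefficient of $y^i$ in the conjugacy equation has the form
$$e_i(\lambda x)=\mu^{-i}Df_{u(x)}e_i(x)+r_i(x).$$
Here $r_1$ is a polynomial expression in $x$ and in $u$ and its derivatives, evaluated at $x$ or $\lambda x$. The term $r_2$ is of the same kind and also involves $e_1$ and $e_1'$. These equations extend first $e_1$ and then $e_2$ to $\mathbb C$. They show that $\log^+\max_{|x|\le|\lambda|^n}\|e_i\|$ increases by $O(d^n)$ from $n$ to $n+1$, so the growth is moderate. The identities persist by analytic continuation. ∎

For every $R$, the map $\Xi$ is biholomorphic near $\overline{\mathbb D}_R\times\{0\}$. We use $(x,y)$ as coordinates along the corresponding part of $W^u(p)$.

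**Lemma 8.** *Suppose that $u(z_0)=v(a)$. Put $\theta=\theta(z_0,a)$ and $u_n(z)=u(\lambda^nz_0+z)$.*

1. *We have $u_n(z)\to u(\theta z)$ locally uniformly, even if $\theta=0$.*
2. *Suppose $\theta\ne0$. Over any fixed disc, for large $n$, there are holomorphic functions $Y_n,Z_n$ with $u_n(Z_n(x))=\Xi(x,Y_n(x))$ and*
$$Z_n(x)\to x/\theta,\qquad \mu^{-n}Y_n(x)\to a.$$
*Moreover, $Y_n$ and $Z_n$ differ by $o(\mu^{2n})$ from polynomials of bounded degree. These polynomials do not depend on the disc, and all estimates are locally uniform.*

*Proof.* Let $x=k(y)$ be the local stable manifold, and put $\xi=x-k(y)$. For bounded $x$ and small $y$,
$$\xi\circ f=\lambda\xi\,(1+O(y)),\qquad y\circ f=\mu y\,(1+O(y)). \tag{4.1}$$
We have $u_{n+1}(\lambda z)=f(u_n(z))$ and $u_n(0)=v(\mu^na)$. Iterating (4.1) gives $\xi\circ u_n=O(1)$ and $y\circ u_n=O(\mu^n)$ on a small disc. Applying $f$ a bounded number of times gives the same bounds on any disc.

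At $v(w)$, for small $w$, we have $d\xi=(1+O(w))\,\Omega(\cdot,v'(w))$ and $y=w+O(w^2)$. Therefore, for large $i$,
$$\xi(u_i(0))=0,\qquad(\xi\circ u_i)'(0)=\theta+O(\mu^i),\qquad y(u_i(0))=\mu^i(a+O(\mu^i)).$$
For $i=\lfloor n/2\rfloor$, (4.1) also gives
$$\begin{aligned}\xi(u_n(z))&=\lambda^{n-i}\,\xi(u_i(\lambda^{i-n}z))\,(1+O(\mu^i)),\\ y(u_n(z))&=\mu^{n-i}\,y(u_i(\lambda^{i-n}z))\,(1+O(\mu^i)).\end{aligned}$$
By Cauchy's estimates, there is $\gamma<1$ such that
$$x(u_n(z))=\theta z+O(\gamma^n),\qquad y(u_n(z))=\mu^n(a+O(\gamma^n)). \tag{4.2}$$
This proves everything except the polynomial approximation.

Let $\mathcal N_j$ be the Taylor polynomial of $f^j$ of order two in $y$. It has the form $(\lambda^jx+yA_j+y^2B_j,\ \mu^jy+y^2C_j)$, where
$$\begin{aligned}A_{j+1}&=\lambda A_j+\mu^jp_1(\lambda^jx),\qquad C_{j+1}=\mu C_j+\mu^{2j}p_3(\lambda^jx),\\ B_{j+1}&=\lambda B_j+C_j\,p_1(\lambda^jx)+\mu^jA_j\,p_1'(\lambda^jx)+\mu^{2j}p_2(\lambda^jx).\end{aligned}$$
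So $\mathcal N_j$ is a polynomial map whose degree is bounded independently of $j$.

For any fixed $R$ and large $j$, (4.1) shows that $f^j$ is defined in our coordinates and uniformly bounded on $\{|x|,|y|\le R|\lambda|^{-j}\}$. On the bidisc of half this size, Cauchy's estimates give $f^j-\mathcal N_j=O(\lambda^{3j}y^3)$, and $\mathcal N_j$ has Lipschitz constant $O(\lambda^j)$.

Choose $\varepsilon>0$ with $|\lambda/\mu|^{3\varepsilon}|\mu|<1$, and put $j=\lfloor\varepsilon n\rfloor$. In the identity
$$u_n(z)=f^j\big(u_{n-j}(\lambda^{-j}z)\big),$$
replace $f^j$ by $\mathcal N_j$, and replace the coordinates of $u_{n-j}$ by their Taylor polynomials of degree $K$ at $0$. The total error is
$$O(\lambda^{3j}\mu^{3(n-j)})+O(\lambda^{j-Kj}).$$
For a fixed large $K$ this is $o(\mu^{2n})$. Thus $x\circ u_n$ and $y\circ u_n$ are polynomials of bounded degree up to $o(\mu^{2n})$.

Finally, $Z_n(x)$ is the fixed point of $Z\mapsto Z+\theta^{-1}\big(x-x(u_n(Z))\big)$. By (4.2), this map has derivative $O(\gamma^n)$ on bounded sets. Starting from $x/\theta$, a bounded number of iterations therefore computes $Z_n$ up to $o(\mu^{2n})$. This proves the assertion for $Z_n$, and then for $Y_n=y\circ u_n\circ Z_n$. ∎

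### The stable germs

Let $b\in S^u$, let $(b,w_b)\in\mathcal H$ be its pair, and put $\theta_b=\theta(b,w_b)$. Along $y=0$ we have $dy=\Omega(u',\cdot)$. So in our coordinates
$$v(w_b+t/\theta_b)=\big(b+\sigma(b)t+\tau(b)t^2,\ t+\nu(b)t^2\big)+O(t^3). \tag{4.3}$$
This defines functions $\sigma,\tau,\nu$ on $S^u$. Put
$$\kappa=\tau+2\nu\sigma,\qquad \sigma_2=\kappa-3\nu\sigma. \tag{4.4}$$
The germ (4.3) is the graph $x=b+\sigma(b)y+\sigma_2(b)y^2+O(y^3)$.

Similarly, for $a\in S^s$, let $(z_a,a)\in\mathcal H$ be its pair and put $\theta_a=\theta(z_a,a)$. Let $Y_n,Z_n$ be given by Lemma 8 for this pair. They depend on $a$ but not on $b$.

By transversality, for large $n$ the equation
$$u(\lambda^nz_a+z)=v(w_b+t/\theta_b) \tag{4.5}$$
has a unique solution $(z_n,t_n)$ near $(b/\theta_a,0)$, and this solution tends to $(b/\theta_a,0)$. It defines an element of $\mathcal H$. Let $\theta_n$ be the value of $\theta$ at that element, and put $\rho_n=\theta_b/\theta_n$.

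**Lemma 9.** *For fixed $a\in S^s$ and $b\in S^u$,*
$$t_n=Y_n(b)-\nu(b)a^2\mu^{2n}+o(\mu^{2n}), \tag{4.6}$$
$$\rho_n=Z_n'(b)-2\theta_a^{-1}\nu(b)a\mu^n+o(\mu^n), \tag{4.7}$$
$$z_n=Z_n(b)+\rho_n\sigma(b)t_n+\theta_a^{-1}\kappa(b)a^2\mu^{2n}+o(\mu^{2n}). \tag{4.8}$$
*In particular,*
$$z_n=Z_n(b)+\theta_a^{-1}\sigma(b)a\mu^n+o(\mu^n). \tag{4.9}$$

*Proof.* By Lemma 8, we have $Y_n'=o(\mu^n)$, $Z_n'\to\theta_a^{-1}$ and $Z_n''\to0$. Let $x_n=b+\sigma t_n+\tau t_n^2+O(t_n^3)$ be the first coordinate of the intersection point. The second coordinate gives $t_n+\nu t_n^2+O(t_n^3)=Y_n(x_n)$. Hence $t_n=a\mu^n+o(\mu^n)$, and (4.6) follows.

The tangent vectors $u'$ and $v'$ at the intersection point are
$$\frac{(1,Y_n'(x_n))}{Z_n'(x_n)}\qquad\text{and}\qquad\theta_b\big(\sigma+O(t_n),\ 1+2\nu t_n+O(t_n^2)\big).$$
Since $\Omega=(1+O(y^2))\,dx\wedge dy$, we get $\theta_n=\theta_b(1+2\nu t_n)/Z_n'(b)+o(\mu^n)$. This gives (4.7).

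Finally,
$$z_n=Z_n(x_n)=Z_n(b)+Z_n'(b)(\sigma t_n+\tau t_n^2)+o(\mu^{2n}).$$
Substituting the value of $Z_n'(b)$ from (4.7) gives (4.8). ∎

We will use these formulas through the following observation.

**(L)** *A pointwise limit on $S^u$ of polynomials of bounded degree is a polynomial on $S^u$. The same holds for $\mathbb R$-polynomials.*

Indeed, a finite-dimensional space of functions is closed under pointwise limits. When taking limits, we pass to a subsequence along which $(\lambda/|\lambda|)^n$ and $(\mu/|\mu|)^n$ tend to 1.

We say that a subset of $\mathbb C$ *spans* if it spans $\mathbb C$ over $\mathbb R$.

**Lemma 10.**

1. *Each $b_0\in S^u$ is a limit of points $b_k\in S^u\setminus\{b_0\}$ with $\sigma(b_k)\to\sigma(b_0)$.*
2. *Suppose that $S^u$ spans. If $F_0,\dots,F_r$ are complex polynomials in three variables and*
$$\sum_jF_j(b,\sigma(b),\sigma_2(b))\,\bar b^{\,j}=0\quad\text{on }S^u,$$
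*then each $F_j(b,\sigma(b),\sigma_2(b))$ vanishes on $S^u$. In particular, no nonzero $\mathbb R$-polynomial vanishes on $S^u$.*

*Proof.* Let $(x',y')$ be the coordinates along $W^s(p)$ given by Lemma 7 for $f^{-1}$. Near $u(b_0)$, the level curve $y'=\varepsilon$ is a graph $x=\chi(\varepsilon,y)$, where $\chi$ is holomorphic and $\partial_\varepsilon\chi(0,0)\ne0$.

Let $b\in S^u$. By Lemma 8 for $f^{-1}$, the manifold $W^s(p)$ contains graphs $y'=\lambda^{-k}(b+o(1))$. Near $u(b_0)$ these have the form $x=\chi(\lambda^{-k}b,y)+o(\lambda^{-k})$, uniformly in $y$. Taking Taylor coefficients in $y$, we obtain points $b_k\in S^u$ with
$$(b_k,\sigma(b_k),\sigma_2(b_k))=(b_0,\sigma(b_0),\sigma_2(b_0))+\lambda^{-k}b\,(c_0,c_1,c_2)+o(\lambda^{-k}).$$
Here $c_0\ne0$, and the $c_i$ do not depend on $b$. This proves part 1.

Let $F=\sum F_j\bar b^{\,j}$, regarded as a polynomial in four variables. Expanding the relation $F=0$ along $b_k$ gives
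$$C\,b+\frac{\partial F}{\partial\bar b}\Big|_{b_0}\,\overline{c_0b}=0\qquad\text{for all }b\in S^u,$$
with $C$ independent of $b$. Since $S^u$ spans, $\partial F/\partial\bar b$ vanishes at $b_0$. Thus the relation can be differentiated formally with respect to $\bar b$. Doing so $r$ times shows that $F_r$ vanishes, and descending induction proves part 2. ∎

## 5. Two non-degeneracy results

**Proposition 11.** *There are no polynomials $P$ and $Q\ne0$ with $Q\sigma=P$ on $S^u$.*

*Proof.* Suppose there are, and put $R=P/Q$. By Lemma 10(1), we have $\sigma=R$ on all of $S^u$, including the zeros of $Q$.

Let $h^u(z)$ be the slope of the vector $R(z)u'(z)+e_1(z)$, and let $h^s(w)$ be the slope of $v'(w)$. By (4.3), they agree on $\mathcal H$. Neither is identically infinite, since $v(\mathbb C)$ is not contained in a line. So they form a matching pair.

The derivative $Df$ preserves tangent lines to $W^s(p)$. Hence $h^u(\lambda z)$ is the image of $h^u(z)$ under the Möbius map induced by $Df_{u(z)}$. This holds on $S^u$, and therefore everywhere. Theorem 5(2) now gives an $f$-invariant rational line field on $\mathbb C^2$, contradicting (F1). ∎

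**Proposition 12.** *The functions $\nu,\kappa$ on $S^u$ and their counterparts for $f^{-1}$ on $S^s$ cannot all be polynomials.*

*Proof.* Suppose they are. We construct an invariant polynomial connection and then show that none exists.

A divergence-free homogeneous quadratic map $\mathbb C^2\to\mathbb C^2$ is the Hamiltonian vector field of a cubic form. If it vanishes at two independent vectors, the cubic has two double roots and is zero. These maps form a space of dimension four. So for each $q=u(z)=v(w)$ with $(z,w)\in\mathcal H$, there is a unique such map $Q_q$ with
$$Q_q(u'(z))=u''(z),\qquad Q_q(v'(w))=v''(w).$$

For a local biholomorphism $F$, the divergence of $\zeta\mapsto DF^{-1}D^2F(\zeta,\zeta)$ is $2\,d\log\det DF(\zeta)$. This vanishes for $F=f$, and also for $F=\Xi$ along $y=0$. Uniqueness therefore gives
$$Q_{f(q)}(Df_q\zeta)=Df_q\,Q_q(\zeta)+D^2f_q(\zeta,\zeta). \tag{5.1}$$

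Consider the divergence-free map
$$Q^0_b(\zeta_1,\zeta_2)=\big(-4\nu(b)\zeta_1\zeta_2+2\kappa(b)\zeta_2^2,\ \ 2\nu(b)\zeta_2^2\big).$$
It sends $(1,0)$ to $0$ and $(\sigma,1)$ to $(2\tau,2\nu)$. By (4.3) and uniqueness,
$$Q_{u(b)}(D\Xi\,\zeta)=D\Xi\,Q_b^0(\zeta)+D^2\Xi(\zeta,\zeta),$$
where the derivatives of $\Xi$ are taken at $(b,0)$. Since $\det D\Xi(b,0)$ is constant, the coefficients of $Q_{u(b)}$ extend to entire functions of $b$ of moderate growth.

By symmetry, the same is true along $v$, so the coefficients of $Q$ form matching pairs. By (5.1) and Theorem 5(2), $Q$ extends rationally to $\mathbb C^2$ and still satisfies (5.1). Its polar curve is invariant, hence empty.

Thus $\gamma''=Q_\gamma(\gamma')$ is the geodesic equation of a polynomial, torsion-free, $f$-invariant connection. The connection preserves $\Omega$ because $Q$ is divergence-free. Its Ricci tensor is therefore symmetric, as well as polynomial and $f$-invariant.

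The entire function $k(w)=\mathrm{Ric}(v'(w),v'(w))$ satisfies $k(w)=\mu^2k(\mu w)$, so $k=0$. If $\mathrm{Ric}\not\equiv0$, the slope of $v'$ is therefore algebraic over $\mathbb C(v)$. By Lemma 4 for $f^{-1}$, it then defines an invariant rational line field, contradicting (F1). Hence $\mathrm{Ric}=0$. In dimension two this means that the connection is flat.

Since $\mathbb C^2$ is simply connected, each covector at $p$ is the differential of a unique entire function $\ell$ with $\ell(p)=0$ and $d\ell$ parallel. Choose the covector $\Omega(\cdot,v'(0))$. By uniqueness, $\ell\circ f=\lambda\ell$. It follows that $\ell(u(z))=z$ and $\ell(v(w))=0$. This is impossible at a point of $\mathcal H$. ∎

## 6. Proofs of the main results

Let $f,g,\varphi$ be as in Theorem 1. After polynomial conjugacies, both maps are compositions of Hénon maps. After passing to iterates, $p$ is fixed. This loses nothing: if a polynomial map agrees with $\varphi$ or $\bar\varphi$ on $J_f^*$, it satisfies the original conjugacy equation by Zariski density.

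A tilde denotes objects attached to $g$ and $\tilde p=\varphi(p)$.

### 6.1. The conjugacy is real linear on $S^u$ and $S^s$

For $b\in S^u$, differentiability gives
$$\varphi(u(\lambda^{-n}b))=\tilde p+L(\lambda^{-n}b\,u'(0))+o(\lambda^{-n}). \tag{6.1}$$
Apply $g^k$, rescale, and pass to a limit along a subsequence. We get $Dg_{\tilde p}^kL(bu'(0))=L(\lambda^kbu'(0))$ for all $k\in\mathbb Z$. Together with the symmetric identity, this shows that $\tilde p$ is a saddle.

By (6.1), $\varphi(u(b))$ lies in $W^u(\tilde p)$. Write it as $\tilde u(b')$. The left side of (6.1) is then $\tilde u(\tilde\lambda^{-n}b')$, and comparing sizes gives $|\tilde\lambda|=|\lambda|$. Along a subsequence on which the arguments of $\lambda^n$ and $\tilde\lambda^n$ both tend to zero, we obtain $b'\tilde u'(0)=L(bu'(0))$. The same reasoning applies to $v$.

Hence $|\tilde\mu|=|\mu|$, and there are invertible $\mathbb R$-linear maps $A,B:\mathbb C\to\mathbb C$ with
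$$\varphi\circ u=\tilde u\circ A\ \text{ on }S^u,\qquad \varphi\circ v=\tilde v\circ B\ \text{ on }S^s.$$
If $S^u$ does not span, $A$ is prescribed only on a real line, and we choose its complex linear extension. We do the same for $B$. In all cases,
$$A(\lambda z)=\tilde\lambda Az,\qquad B(\mu w)=\tilde\mu Bw.$$
If $L$ is complex linear, then so are $A$ and $B$.

**Proposition 13.** *If $A$ and $B$ are complex linear, then $\varphi$ is the restriction of a polynomial automorphism.*

*Proof.* The coordinates of $\tilde u\circ A$ and $\tilde v\circ B$ agree on $\mathcal H$. They have moderate growth because $d(g)\le d$. Also, $\tilde u(A(\lambda z))=g(\tilde u(Az))$. By Theorem 5(2), there is a rational map $\Phi$ with $\Phi\circ u=\tilde u\circ A$, and then $\Phi\circ f=g\circ\Phi$.

The extension $\mathbb C(\tilde u\circ A)\subset\mathbb C(u)$ is finite, since both fields are finitely generated of transcendence degree two. By Lemma 4 for $g$, it is trivial. So $\Phi$ is birational. The polar curves of $\Phi$ and $\Phi^{-1}$ are invariant under $f$ and $g$ respectively, hence empty. Thus $\Phi$ is a polynomial automorphism. It agrees with $\varphi$ on $u(S^u)$, which is dense in $J^*_f$. ∎

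### 6.2. Comparing the asymptotics

Take $a\in S^s$ and $b\in S^u$. Applying $\varphi$ to the homoclinic point (4.5) gives
$$\tilde u(\tilde\lambda^nAz_a+Az_n)=\tilde v\big(Bw_b+B(t_n/\theta_b)\big). \tag{6.2}$$
Put $\tilde\theta_a=\tilde\theta(Az_a,Ba)$ and let $n\to\infty$. Lemma 8(1) for $g$ and the injectivity of $\tilde u$ give $\tilde\theta_aA(b/\theta_a)=Ab$. In particular $\tilde\theta_a\ne0$, so $(A,B)$ maps $\mathcal H$ into $\tilde{\mathcal H}$.

The identity extends from $b\in S^u$ to all of $\mathbb C$, by real linearity if $S^u$ spans and by complex linearity otherwise. By symmetry, if $\theta$ and $\tilde\theta$ are the values at any element of $\mathcal H$ and at its image, then
$$A(\theta z)=\tilde\theta Az,\qquad B(\theta w)=\tilde\theta Bw\qquad(z,w\in\mathbb C). \tag{6.3}$$
By (6.2), (6.3) and uniqueness, the solution of (4.5) for $g$ and the points $Ba,Ab$ is
$$\tilde z_n=Az_n,\qquad\tilde t_n=Bt_n. \tag{6.4}$$

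For $b\in S^u$, define the $\mathbb R$-linear map
$$\Lambda_b(t)=A(\sigma(b)t)-\tilde\sigma(Ab)\,Bt.$$
Formula (4.9) for $f$ and $g$, together with (6.3) and (6.4), gives
$$\tilde\theta_a^{-1}\Lambda_b(\mu^na)=\tilde Z_n(Ab)-AZ_n(b)+o(\mu^n).$$
Divide by $|\mu|^n$, and use Lemma 8(2) and (L). We obtain:

**(P)** *For each $t$ in the real span of $S^s$, the function $b\mapsto\Lambda_b(t)$ is an $\mathbb R$-polynomial on $S^u$. It is a polynomial if $A$ is complex linear.*

### 6.3. Proof of Theorem 1

Write $Az=\alpha_1z+\alpha_2\bar z$ and $Bw=\beta_1w+\beta_2\bar w$.

**Case 1: one of $A,B$ is complex linear or antilinear.** By symmetry we may assume it is $A$. Replacing $(g,\varphi)$ by $(\bar g,\bar\varphi)$ if necessary, we may assume that $A$ is complex linear.

If $S^s$ does not span, $B$ is complex linear by our choice. If $S^s$ spans, (P) shows that both coefficients of
$$\Lambda_b(t)=\big(\alpha_1\sigma(b)-\beta_1\tilde\sigma(Ab)\big)\,t-\beta_2\tilde\sigma(Ab)\,\bar t$$
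are polynomials in $b$. If $\beta_2\ne0$, it follows that $\sigma$ is a polynomial, contradicting Proposition 11. Thus $B$ is complex linear, and Proposition 13 applies.

**Case 2: $\alpha_1,\alpha_2,\beta_1,\beta_2$ are all nonzero.** We show that this cannot happen.

Both $S^u$ and $S^s$ span, by our choice of $A$ and $B$. Comparing the linear and antilinear parts of (6.3) shows that $\tilde\theta=\theta\in\mathbb R$ at every element of $\mathcal H$. Likewise $\tilde\mu=\mu\in\mathbb R$. In particular, $\tilde\rho_n=\rho_n\in\mathbb R$.

*The function $\nu$ is an $\mathbb R$-polynomial.* Take imaginary parts in (4.7) and use (L). This shows that $\operatorname{Im}(\nu(b)a)$ is an $\mathbb R$-polynomial in $b$ for each $a\in S^s$. Since $S^s$ spans, the claim follows.

*The function $\kappa$ is an $\mathbb R$-polynomial.* Fix $a\in S^s$. By (4.6), (4.7) and the previous claim, $t_n$ and $\rho_n$ are $\mathbb R$-polynomials in $b$ of bounded degree, up to pointwise errors $o(\mu^{2n})$ and $o(\mu^n)$ respectively. Also $t_n=O(\mu^n)$ and $\rho_n=O(1)$. By (P), the product $\rho_n\Lambda_b(t_n)$ is therefore an $\mathbb R$-polynomial of bounded degree up to $o(\mu^{2n})$.

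Now (4.8) for $f$ and $g$, with (6.4), gives
$$\begin{aligned}0={}&AZ_n(b)-\tilde Z_n(Ab)+\rho_n\Lambda_b(t_n)\\&+\theta_a^{-1}\mu^{2n}\big[A(\kappa(b)a^2)-\tilde\kappa(Ab)(Ba)^2\big]+o(\mu^{2n}).\end{aligned}$$
By (L), the bracket is an $\mathbb R$-polynomial in $b$ for every $a\in S^s$.

The bracket is a linear combination of $a^2$, $a\bar a$ and $\bar a^2$. These three functions are linearly independent on $S^s$, by Lemma 10(2) for $f^{-1}$. So each coefficient is an $\mathbb R$-polynomial in $b$. The coefficients of $a\bar a$ and $a^2$ are
$$-2\beta_1\beta_2\,\tilde\kappa(Ab)\qquad\text{and}\qquad\alpha_1\kappa(b)-\beta_1^2\,\tilde\kappa(Ab).$$
This proves the claim.

*Both $\nu$ and $\kappa$ are polynomials.* Write $\nu=\sum\nu_j(b)\bar b^{\,j}$ and $\kappa=\sum\kappa_j(b)\bar b^{\,j}$, with polynomials $\nu_j,\kappa_j$. Apply Lemma 10(2) to the identity $\kappa-3\nu\sigma-\sigma_2=0$ from (4.4). It gives $\kappa_j=3\nu_j\sigma$ on $S^u$ for every $j\ge1$. By Proposition 11, $\nu_j=0$, and hence $\kappa_j=0$, for these $j$.

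The assumptions of Case 2 are symmetric, so the counterparts of $\nu$ and $\kappa$ for $f^{-1}$ are also polynomials. This contradicts Proposition 12, and Theorem 1 is proved. ∎

### 6.4. Proof of Corollary 2

The topological entropy of $f$ is $\log d(f)$, both on its maximal compact invariant set and on $J_f^*$ [Sm, BS3]. Hence $d(f)=d(g)$ in each situation of the corollary, and Theorem 1 gives part 1.

In part 2, the differential is complex linear, so the conjugacy agrees on $J_f^*$ with a polynomial automorphism. The set $J_f^*$ supports the measure $T^+\wedge T^-$. This measure gives no mass to proper analytic subsets, because the potentials are continuous. So the two holomorphic maps agree on the whole connected neighborhood. ∎

### 6.5. Proof of Theorem 3

Let $f$ be unstably real. We use the preceding notation for an iterate having a saddle fixed point. By [CD2, §2.2], $S^u$ lies in a real line through $0$. Rescale $u$ so that $S^u\subset\mathbb R$.

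In (4.5), both $\lambda^nz_a$ and $\lambda^nz_a+z_n$ lie in $S^u$, so $z_n$ is real. Since $z_n\to b/\theta_a$, the number $\theta_a$ is real too. Taking imaginary parts in (4.9) and using (L), we find that $\operatorname{Im}(\sigma(b)a)$ is a polynomial in the real variable $b$, for each $a\in S^s$. If $S^s$ spanned, $\sigma$ would be a polynomial, contradicting Proposition 11. So $S^s$ also lies in a line.

Apply §6.1 with $g=\bar f$ and $\varphi(q)=\bar q$. Neither $S^u$ nor $S^s$ spans, so $A$ and $B$ are complex linear. Proposition 13 gives a polynomial automorphism $\Phi$ with $\Phi(q)=\bar q$ on $J_f^*$.

The antiholomorphic map $\iota(q)=\overline{\Phi(q)}$ fixes $J_f^*$ pointwise. The polynomial maps $\iota^2$ and $\iota f\iota^{-1}f^{-1}$ also fix this Zariski dense set pointwise, so both are the identity. Thus $\iota$ is a real structure on the affine plane that commutes with $f$. By Kambayashi's theorem [Ka], every such real structure is polynomially conjugate to the standard one. In the resulting coordinates, $f$ has real coefficients and $J_f^*\subset\mathbb R^2$. ∎
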